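\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title[Explicit non-exact groups and Roe algebras]{Explicit non-exact groups and quasi-local operators outside the Roe algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We write down a finitely generated group whose Cayley graph contains isometric copies of a sequence of expanders, so that the group is not exact. Its relators are read off from the hexadecimal digits of $2\times2$ matrices, with no random choice and no search. The word problem is solvable in polynomial time, and it follows that a finitely presented group with polynomial Dehn function can contain expanders. Over both groups we give a formula for a quasi-local projection whose distance from the uniform Roe algebra is $1/2$, the largest possible value.
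\end{abstract}

\maketitle

\section{Introduction}

An operator over a metric space belongs to the Roe algebra when it can be approximated in norm by operators of finite propagation. Roe \cite{Roe} considered a weaker condition, quasi-locality, which is much easier to verify, and it is natural to ask whether the two conditions agree. \v{S}pakula and Tikuisis \cite{ST} identified the quasi-local operators as a relative commutant, and proved that the conditions agree under straight finite decomposition complexity. \v{S}pakula and Zhang \cite{SZ} extended this to bounded geometry spaces with Yu's property A. In the other direction, Ozawa \cite{Oz23} showed that the conditions differ on any such space that contains expanders. Fu, Li and Zhang \cite{FLZ} have now shown that, for discrete spaces of bounded geometry, they agree exactly when property A holds.

The spaces of most interest in index theory are finitely generated groups and universal covers of closed manifolds. For a group, property A is equivalent to exactness of the reduced C*-algebra \cite{Oz00}. It has been verified for a long list of groups, to which the CAT(0) groups were recently added \cite{Had}. What remains of Roe's question is therefore the problem of understanding where exactness fails, and here there is a shortage of examples.

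There are two constructions of non-exact groups (see the introduction of \cite{BCGO}). Both label the edges of a sequence of finite graphs by letters from a fixed alphabet, and use the words read along cycles as relators. Gromov \cite{Gromov} takes the labels at random; see also \cite{AD}. Osajda \cite{Osajda} obtains a small cancellation labelling, and hence isometrically embedded graphs, from the Lov\'asz local lemma. Esperet and Giocanti \cite{EG} replaced the local lemma by a counting argument. These are proofs of existence. A suitable labelling can be found by a search, but the graph to be labelled is exponentially large compared with its shortest relators. Sapir \cite{Sapir} embedded such groups in fundamental groups of closed aspherical manifolds. To our knowledge, no labelling has been given by a formula, and no non-exact group with polynomial Dehn function was known.

In this paper we supply both. The graphs are Cayley graphs of two fixed matrices modulo powers of $16$. Each vertex, which is a matrix, is coloured by a fixed number of its hexadecimal digits, together with one further bit. We prove that this colouring gives a small cancellation labelling; the proof uses only the arithmetic of $2\times2$ matrices. The resulting group has a polynomial time word problem. By the theorem of Birget, Ol'shanskii, Rips and Sapir \cite{BORS}, it lies in a finitely presented group with polynomial Dehn function. Thus the exactness of CAT(0) groups does not extend to groups with a polynomial isoperimetric inequality.

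We also make the operator explicit. Ozawa's example is built from random subspaces, and is singled out by an averaging argument. Ours is a direct sum of Fourier projections onto parabolas over finite fields. In this way the question of \cite[Question 2.9]{ST} is answered by an example in which both the space and the operator are written down.

Two limitations should be stated. The finitely presented group comes from a general embedding theorem, and we have no short presentation for it. We also do not reach a quadratic Dehn function, nor decide whether a combable group can fail to be exact.

Here is the idea of the labelling. A row of a matrix modulo $16^n$ can be regarded as a point of the torus $\R^2/\Z^2$, on which our two matrices generate an expansive action. As usual in symbolic dynamics, the leading digits seen along a path of length $8k$ determine the next $k$ digits at its midpoint. By itself this is too slow, because the girth of the graph is comparable to the number of digits. We therefore display $m$ equally spaced digits of a matrix that has $mk$ digits. A path of length $8k$ then determines all of them, while the girth is greater than $mk$.

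It remains to stop a large graph from imitating a small one. (The division into these two tasks is the same as in \cite{Osajda}.) An imitation forces a point of the torus to be very close to a rational point with a much smaller denominator. The extra bit flags such points. The key observation is that every sufficiently long path meets an unflagged vertex, and an imitation of that vertex is necessarily flagged.

\textit{Outline.} Section \ref{sec:defs} defines the group and the projection, states the main result, Theorem \ref{thm:main}, and lists the results that we quote. Section \ref{sec:torus} contains three lemmas about the action on the torus. The small cancellation condition is proved in Section \ref{sec:sc}, and the word problem is solved in Section \ref{sec:wp}. Section \ref{sec:ql} deals with the quasi-local projection and its counterpart on a manifold. We close with some questions in Section \ref{sec:more}.

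\section{Definitions and the main result}
\label{sec:defs}

Let $X$ be a discrete metric space of bounded geometry, meaning that for each $R$ the balls of radius $R$ have uniformly bounded cardinality. For $E\subseteq X$, write $1_E$ for the projection of $\ell^2(X)$ onto $\ell^2(E)$.

\begin{defn}
An operator $a\in\mathcal B(\ell^2(X))$ has \emph{finite propagation} if there is $R$ such that $1_Ea1_F=0$ whenever $d(E,F)>R$. The norm closure of the set of these operators is the \emph{uniform Roe algebra} $C^*_u(X)$. The operator $a$ is \emph{quasi-local} if for every $\e>0$ there is $R$ such that $\|1_Ea1_F\|<\e$ whenever $d(E,F)>R$.
\end{defn}

Finite connected graphs $X_k$ of uniformly bounded degree, with $|X_k|\to\infty$, form an \emph{expander sequence} if there is $\kappa>1$ such that
\[
|N_1(E)|\geq\kappa|E|\qquad\text{for all $k$ and all $E\subseteq X_k$ with }|E|\leq|X_k|/2 .
\]
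Here $N_r(E)$ is the set of vertices within distance $r$ of $E$. A group that contains a coarsely embedded expander sequence does not coarsely embed in Hilbert space, and so is not exact; see \cite{NY}.

\begin{defn}
A \emph{labelling} of a graph $\Theta$ by a finite set $\Sigma$ assigns a letter of $\Sigma\sqcup\Sigma^{-1}$ to each oriented edge, so that opposite orientations receive inverse letters. It is \emph{reduced} if distinct edges leaving the same vertex have distinct letters. A path is \emph{reduced} if it never backtracks. A \emph{piece} is a reduced path whose label is also the label of a different path in $\Theta$. A reduced labelling satisfies $C'(\lambda)$ if the length of every piece is less than $\lambda$ times the girth of the component that contains it.
\end{defn}

We now give the construction. Fix an integer $m\geq288$, and put
\[
A=\begin{pmatrix}10&-1\\1&0\end{pmatrix},\qquad
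B=\begin{pmatrix}5&6\\4&5\end{pmatrix},\qquad
S=\{A,A^{-1},B,B^{-1}\}.
\]
For $k\geq1$, let $\Theta_k$ be the graph with vertex set $\SL_2(\Z/16^{mk}\Z)$ and with an edge from $x$ to $xs$ for each $s\in\{A,B\}$. Let $X_k$ be the component of the identity, and let $\Theta=\bigsqcup_{k\geq1}\Theta_k$. We write the entries of a vertex of $\Theta_k$ as hexadecimal numbers with $mk$ digits, counting the digits from the right.

Let $\T=\R^2/\Z^2$. For a row vector $\xi=(a,b)$ put $|\xi|=\max\{|a|,|b|\}$. For $z\in\T$ let $\|z\|$ be the least value of $|\xi|$ over the lifts $\xi$ of $z$. For a vertex $x\in\Theta_k$ with rows $x^{(1)},x^{(2)}$, set
\[
\pi_{r,i}(x)=16^{-ik}x^{(r)}\in\T\qquad(r=1,2;\ 1\leq i\leq m),
\]
and abbreviate $\pi=\pi_{1,1}$.

\begin{defn}
\label{def:G}
A vertex $x\in\Theta_k$ is \emph{flagged} if
\[
\|16^j\pi(x)\|<16^{-4j-1}\qquad\text{for some integer $j$ with }0\leq j<k .
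\]
The \emph{colour} $c(x)$ consists of the digits in places $k,2k,\dots,mk$ of the four entries of $x$, together with one bit saying whether $x$ is flagged. It lies in the set $C=\{0,\dots,15\}^{4m}\times\{0,1\}$, which does not depend on $k$. Put
\[
\Sigma=\big(C\times\{A,B\}\times C\big)\sqcup\{\tau\},
\]
and label the edge from $x$ to $xs$ by $(c(x),s,c(xs))$, for $s\in\{A,B\}$. Finally, define
\[
G=\langle\,\Sigma\mid\text{the labels of all closed paths in }\Theta\,\rangle .
\]
\end{defn}

The labelling is reduced, because the label of an edge records the element of $S$ by which one multiplies. The letter $\tau$ labels no edge, and serves only to keep the graphs apart. Define $\iota_k\colon X_k\to G$ by $\iota_k(x)=\tau^kw$, where $w$ is the label of any path from the identity matrix to $x$. The exponent sum of $\tau$ is a homomorphism $G\to\Z$, so the maps $\iota_k$ have disjoint images.

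Next we define the operator.

\begin{defn}
\label{def:P}
Let $p=p_k$ be the largest prime with $p^2\leq|X_k|$. Order the vertices of $X_k$ lexicographically by their entries, and identify the first $p^2$ of them, in order, with the lexicographically ordered set $\F_p^2$. Let $P_k$ be the operator on $\ell^2(X_k)$ with matrix entries
\[
P_k\big((a,b),(a',b')\big)=\frac1{p^2}\sum_{n\in\F_p}e^{2\pi\mathrm i((a-a')n+(b-b')n^2)/p}
\]
on $\F_p^2\times\F_p^2$, and with all other entries zero. If $\Gamma$ is a group containing $G$, we use the maps $\iota_k$ to regard $P=\bigoplus_kP_k$ as an operator on $\ell^2(\Gamma)$.
\end{defn}

The main result is the following.

\begin{thm}
\label{thm:main}
With the notation above, the following hold.
\begin{enumerate}
\item[(i)] The girth of $\Theta_k$ is greater than $mk$, and every piece in $\Theta_k$ has length less than $48k$. Hence the labelling of $\Theta$ satisfies $C'(48/m)$, and in particular $C'(1/6)$.
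\item[(ii)] The graphs $X_k$ form an expander sequence, and each $\iota_k$ is an isometric embedding for the word metric of $\Sigma$. Hence $G$ is not exact, and does not coarsely embed in Hilbert space.
\item[(iii)] The word problem of $G$ is solvable in deterministic polynomial time.
\item[(iv)] $G$ is an undistorted subgroup of a finitely presented group $H$ with polynomially bounded Dehn function. The group $H$ contains a quasi-isometrically embedded expander sequence, and is not exact.
\item[(v)] For $\Gamma=G$ and for $\Gamma=H$, the operator $P$ on $\ell^2(\Gamma)$ is a quasi-local projection, and its distance from $C^*_u(\Gamma)$ is $1/2$.
\end{enumerate}
\end{thm}

\subsection{Results from the literature}

We use three theorems. The first belongs to Gromov's graphical small cancellation theory \cite{Gromov}, as developed in \cite{Ollivier,Gruber}. For (a), see \cite[Lemma 2.15]{GS} or \cite{Osajda}. Part (b) is Greendlinger's lemma \cite[Chapter V]{LS}, applied to the diagrams provided by \cite[Lemma 2.13]{Gruber}, whose interior arcs are pieces.

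\begin{thm}
\label{thm:graphical}
Let $\Theta$ be a disjoint union of finite connected graphs, with a $C'(1/6)$ labelling by a finite set $\Sigma$. Let $G$ be the group with generators $\Sigma$ whose relators are the labels of the closed paths in $\Theta$.
\begin{enumerate}
\item[(a)] Every label-preserving map from a component of $\Theta$ to the Cayley graph of $G$ is an isometric embedding.
\item[(b)] Let $w$ be a non-empty cyclically reduced word that represents the identity. Then some cyclic permutation of $w$ begins with the label of a path in $\Theta$ which can be completed to a simple closed path by appending at most three pieces.
\end{enumerate}
\end{thm}

\begin{thm}[Bourgain--Varj\'u {\cite[Theorem 1]{BV}}]
\label{thm:BV}
Let $S\subseteq\SL_2(\Z)$ be a finite symmetric set generating a Zariski dense subgroup $\Lambda$ of $\SL_2$. As $q$ ranges over the positive integers, the Cayley graphs of the images of $\Lambda$ in $\SL_2(\Z/q\Z)$, with respect to the images of $S$, have a common expansion constant $\kappa>1$.
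\end{thm}

\begin{thm}[Birget--Ol'shanskii--Rips--Sapir \cite{BORS}]
\label{thm:BORS}
A finitely generated group whose word problem is in NP is an undistorted subgroup of a finitely presented group with polynomially bounded Dehn function.
\end{thm}

\section{Orbits on the torus}
\label{sec:torus}

Matrices act on row vectors from the right. For $\xi=(a,b)$ we have
\[
\xi A=(10a+b,-a),\qquad \xi A^{-1}=(-b,a+10b),
\]
and $\xi B^{\pm1}=(5a\pm4b,\pm6a+5b)$. In particular,
\begin{equation}
\label{eq:lip}
|\xi s|\leq11|\xi|\quad\text{and}\quad\|zs\|\leq11\|z\|\qquad(\xi\in\R^2,\ z\in\T,\ s\in S).
\end{equation}
Writing $\sigma=a+b$ and $\delta=a-b$, define four cones by
\begin{align*}
R_A&=\{3|a|<|b|\},&R_{A^{-1}}&=\{3|b|<|a|\},\\
R_B&=\{3|\sigma|<|\delta|\},&R_{B^{-1}}&=\{3|\delta|<|\sigma|\}.
\end{align*}
On the first two cones the ratio $|\sigma|/|\delta|$ lies between $1/2$ and $2$, so the four cones are pairwise disjoint. We start with a ping-pong estimate.

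\begin{lemma}
\label{lem:pingpong}
Let $w=s_1\cdots s_\ell$ be a reduced word over $S$ with $\ell\geq1$, and let $\xi\neq0$ lie outside $R_{s_1}$. Then $\xi w\in R_{s_\ell^{-1}}$ and $|\xi w|\geq2^\ell|\xi|$.
\end{lemma}

\begin{proof}
Since $R_{s_i^{-1}}$ is disjoint from $R_{s_{i+1}}$, it is enough to treat $\ell=1$.

If $\xi\notin R_A$, then $|b|\leq3|a|$ and $a\neq0$. Therefore $|10a+b|\geq7|a|$. This shows that $\xi A\in R_{A^{-1}}$, and that $|\xi A|\geq7|a|\geq2|\xi|$.

In the coordinates $(\sigma,\delta)$, the matrix $B$ acts by $(\sigma,\delta)\mapsto(10\sigma+\delta,-\sigma)$, and $|\xi|=(|\sigma|+|\delta|)/2$. If $\xi\notin R_B$, the same computation gives $\xi B\in R_{B^{-1}}$. It also gives $|\xi B|\geq4|\sigma|$, while $|\xi|\leq2|\sigma|$.

The cases of $A^{-1}$ and $B^{-1}$ follow by exchanging the two coordinates.
\end{proof}

An \emph{orbit segment of radius $\ell$}, in $\T$ or in $\R^2$, is a sequence $(z_t)_{|t|\leq\ell}$ with $z_{t+1}=z_ts_t$, where $s_{-\ell}\cdots s_{\ell-1}$ is a reduced word over $S$. An integer multiple of an orbit segment is an orbit segment. So is the difference of two orbit segments that follow the same word.

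The next lemma is the usual expansiveness of hyperbolic toral automorphisms, in a form that is uniform over reduced words.

\begin{lemma}
\label{lem:expansive}
Let $\ell\geq1$.
\begin{enumerate}
\item[(a)] If $(\xi_t)_{|t|\leq\ell}$ is an orbit segment in $\R^2$, then
\[
|\xi_0|\leq2^{-\ell}\max\{|\xi_{-\ell}|,|\xi_\ell|\}.
\]
\item[(b)] If $(z_t)_{|t|\leq\ell}$ is an orbit segment in $\T$ with $\|z_t\|<1/16$ for all $t$, then $\|z_0\|<2^{-\ell}/16$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a): The reduced words that carry $\xi_0$ to $\xi_\ell$ and to $\xi_{-\ell}$ begin with the distinct letters $s_0$ and $s_{-1}^{-1}$. The vector $\xi_0$ lies outside at least one of the two corresponding cones, so Lemma \ref{lem:pingpong} applies.

(b): Lift $z_t$ to $\xi_t$ with $|\xi_t|<1/16$. The vector $\xi_{t+1}-\xi_ts_t$ has integer coordinates, and its norm is less than $12/16$ by \eqref{eq:lip}. Hence it is zero. Thus $(\xi_t)$ is an orbit segment in $\R^2$, and we apply (a).
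\end{proof}

The last lemma says that an orbit cannot remain well approximable for long. Its proof, which escapes from one denominator at a time, is in the spirit of Schmidt's games \cite{Schmidt}.

\begin{lemma}
\label{lem:escape}
Let $k\geq1$, and let $(z_t)_{|t|\leq4k}$ be an orbit segment in $\T$ with $\|16^{k-1}z_0\|\geq1/16$. Then there is $t$ with $|t|\leq4k$ such that
\[
\|16^jz_t\|\geq16^{-4j-1}\qquad\text{for all }0\leq j<k .
\]
\end{lemma}

\begin{proof}
We choose $t_{k-1},t_{k-2},\dots,t_0$ in turn, so that
\[
\|16^jz_{t_j}\|\geq1/16\qquad\text{and}\qquad|t_{j-1}-t_j|\leq4 .
\]
Begin with $t_{k-1}=0$. Suppose that $t_j$ has been chosen, with $j\geq1$. Then
\[
\|16^{j-1}z_{t_j}\|\geq\tfrac1{16}\|16^jz_{t_j}\|\geq2^{-4}/16 .
\]
Apply Lemma \ref{lem:expansive}(b) to the segment $(16^{j-1}z_t)_{|t-t_j|\leq4}$. It shows that some term of this segment has norm at least $1/16$, and we let $t_{j-1}$ be the index of such a term.

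Now take $t=t_0$. We have $|t|\leq4(k-1)$, and $|t-t_j|\leq4j$ for each $j$. By \eqref{eq:lip},
\[
\|16^jz_t\|\geq11^{-4j}\|16^jz_{t_j}\|\geq16^{-4j-1}.\qedhere
\]
\end{proof}

\section{Proof of (i) and (ii)}
\label{sec:sc}

We first record three consequences of the definitions.
\begin{enumerate}
\item[(P1)] $\pi_{r,i}(xs)=\pi_{r,i}(x)s$ for $s\in S$. So each $\pi_{r,i}$ sends the vertices of a reduced path of length $2\ell$ to an orbit segment of radius $\ell$.
\item[(P2)] The digits in place $ik$ of the row $x^{(r)}$ are the first hexadecimal digits of the coordinates of $\pi_{r,i}(x)\in[0,1)^2$. So if $x\in\Theta_k$ and $x'\in\Theta_{k'}$ have the same colour, then $\|\pi_{r,i}(x)-\pi_{r,i}(x')\|<1/16$ for all $r$ and $i$.
\item[(P3)] If $x\in\Theta_k$, then $16^k\pi(x)=0$ and $\|16^{k-1}\pi(x)\|\geq1/16$. The inequality holds because the first row of $x$ has an odd entry.
\end{enumerate}

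\begin{proof}[Proof of Theorem \ref{thm:main} (i)]
For the girth we use the argument of Margulis \cite{Margulis}. A cycle of length $\ell$ in $\Theta_k$ gives a reduced word $w$ of length $\ell$ over $S$ with $w\equiv1$ modulo $16^{mk}$. One of the vectors $\xi=(1,0)$, $\xi=(0,1)$ lies outside the cone of the first letter of $w$. For that vector, $\xi w\neq\xi$ by Lemma \ref{lem:pingpong}. Therefore
\[
16^{mk}\leq|\xi w-\xi|\leq11^\ell+1<16^\ell ,
\]
and so $\ell>mk$.

Now let $\gamma$ in $\Theta_k$ and $\gamma'$ in $\Theta_{k'}$ be distinct reduced paths with the same label, where $k\leq k'$. It suffices to show that their length is less than $48k$. Suppose that it is not. Let $(x_t)_{|t|\leq24k}$ and $(x'_t)_{|t|\leq24k}$ be the vertices of corresponding subpaths. The two subpaths follow the same word over $S$, and $c(x_t)=c(x'_t)$ for every $t$. By (P1) and (P2), for all $r$ and $i$ the sequence
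\begin{equation}
\label{eq:diff}
\big(\pi_{r,i}(x_t)-\pi_{r,i}(x'_t)\big)_{|t|\leq24k}
\end{equation}
is an orbit segment whose terms all have norm less than $1/16$.

\medskip
\textit{Case 1: $k=k'$.} Lemma \ref{lem:expansive}(b), with $\ell=4k$, gives
\begin{equation}
\label{eq:close}
\|\pi_{r,i}(x_0)-\pi_{r,i}(x'_0)\|<16^{-k-1}\qquad\text{for all $r$ and $i$}.
\end{equation}
We show by induction on $i$ that $x_0\equiv x'_0$ modulo $16^{ik}$. There is nothing to prove for $i=0$. If the congruence holds for $i-1$, then the difference in \eqref{eq:close} belongs to $16^{-k}\Z^2/\Z^2$, and so it is zero for $r=1,2$. This is the congruence for $i$.

Taking $i=m$ gives $x_0=x'_0$. As the labelling is reduced, it follows that $\gamma=\gamma'$, a contradiction.

\medskip
\textit{Case 2: $k<k'$.} By (P3), Lemma \ref{lem:escape} applies to $(\pi(x_t))_{|t|\leq4k}$. It provides $t$ with $|t|\leq4k$ such that $x_t$ is not flagged. The segment \eqref{eq:diff} extends at least $20k$ steps on either side of $t$, so Lemma \ref{lem:expansive}(b) gives
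\[
\|\pi(x_t)-\pi(x'_t)\|<2^{-20k}/16=16^{-5k-1}.
\]
Multiply by $16^k$. Since $16^k\pi(x_t)=0$, we obtain
\[
\|16^k\pi(x'_t)\|<16^{-4k-1}.
\]
As $k<k'$, this says that $x'_t$ is flagged. Hence $c(x_t)\neq c(x'_t)$, which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (ii)]
By (i) and Theorem \ref{thm:graphical}(a), each $\iota_k$ is an isometric embedding. Lemma \ref{lem:pingpong} shows that $A$ and $B$ generate a free group $\Lambda$ of rank two. Proper algebraic subgroups of $\SL_2$ are virtually solvable, so $\Lambda$ is Zariski dense. The graph $X_k$ is the Cayley graph of the image of $\Lambda$ modulo $16^{mk}$, and $|X_k|>mk$ by (i). Theorem \ref{thm:BV} now shows that $(X_k)$ is an expander sequence.
\end{proof}

\begin{remark}
Theorem \ref{thm:BV} is not needed to see that $G$ is not exact. The $X_k$ are $4$-regular and their girths tend to infinity. By an elementary argument of Willett \cite{Willett}, this already prevents property A.
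\end{remark}

\section{Proof of (iii) and (iv)}
\label{sec:wp}

The graph $\Theta_k$ has exponentially many vertices in terms of $k$, so an efficient algorithm cannot search it. However, a vertex has only $O(k)$ digits, and its colour and its neighbours can be computed in time polynomial in $k$. The two lemmas below take the place of a search.

\begin{lemma}
\label{lem:decode}
Given $k\geq1$ and a reduced word $u$ over $\Sigma$ with $|u|\geq8k$, one can decide in time polynomial in $|u|$ whether $u$ labels a path in $\Theta_k$. If it does, the path is unique and can be found in the same time.
\end{lemma}

\begin{proof}
Assume that there is such a path, and let $(x_t)_{|t|\leq4k}$ be the vertices of its initial segment of length $8k$. We show how to compute $x_0$ from $u$.

Fix $r$ and $i$. From $u$ we read the letters $s_t\in S$. By (P2), we also read the centre $y_t$ of a square of side $1/16$ that contains $\pi_{r,i}(x_t)$. Write $\pi_{r,i}(x_t)=y_t+e_t$, where $e_t\in\R^2$ and $|e_t|\leq1/32$. The vector $\eta_t=e_{t+1}-e_ts_t$ satisfies
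\[
\eta_t\equiv y_ts_t-y_{t+1}\pmod{\Z^2},\qquad|\eta_t|\leq12/32<1/2 .
\]
These conditions determine $\eta_t$. Hence each $e_t$ is a known affine function of $e_0$.

The conditions $|e_t|\leq1/32$ thus form a system of $O(k)$ linear inequalities in two unknowns, with rational coefficients having $O(k)$ digits. The solution set is a non-empty bounded polygon. We find a point $e'_0$ of it by testing the intersections of pairs of boundary lines. Let $e'_t$ be the corresponding values of the affine functions. Then $(e_t-e'_t)$ is an orbit segment in $\R^2$, so Lemma \ref{lem:expansive}(a) gives $|e_0-e'_0|\leq16^{-k-1}$.

We now know each $\pi_{r,i}(x_0)$ to within $16^{-k-1}$. Once $x_0$ is known modulo $16^{(i-1)k}$, the point $\pi_{r,i}(x_0)$ lies in a known coset of $16^{-k}\Z^2/\Z^2$, and is found by rounding. This yields $x_0$ modulo $16^{ik}$, and after $m$ rounds it yields $x_0$.

For an arbitrary input, run this procedure. Then check that the resulting matrix has determinant $1$, and that the path it determines has label $u$. If any step fails, there is no such path.
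\end{proof}

\begin{lemma}
\label{lem:short}
Given vertices $x,x'\in\Theta_k$, one can decide in time polynomial in $k$ whether they are joined by a path of length less than $144k$, and find such a path if there is one.
\end{lemma}

\begin{proof}
We must decide whether $x^{-1}x'$ is the image of a reduced word $w$ over $S$ of length less than $144k$. The entries of such a word have absolute value at most $11^{144k}<16^{mk}/2$. So its matrix must be the lift $g$ of $x^{-1}x'$ whose entries lie in $[-16^{mk}/2,16^{mk}/2)$.

The vector $\xi=(2,1)$ lies in none of the four cones. By Lemma \ref{lem:pingpong}, if $w$ is non-empty then its last letter is the unique $s$ with $\xi g\in R_{s^{-1}}$. Replace $g$ by $gs^{-1}$ and repeat. The word $w$ exists exactly when this process reaches the identity matrix in fewer than $144k$ steps, and in that case the process produces it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (iii) and (iv)]
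We use Dehn's algorithm. Let $w$ be a cyclically reduced word over $\Sigma$. Call a pair $(u,k)$ \emph{reducing} if
\begin{itemize}
\item $u$ is an initial segment of a cyclic permutation of $w$, with $|u|\geq144k$, and
\item $u$ labels a path in $\Theta_k$ whose endpoints are joined by a path of length less than $144k$.
\end{itemize}
Given a reducing pair, replace $u$ by the label of the shorter path and cyclically reduce. This shortens $w$, and does not change its conjugacy class in $G$.

Suppose that $w$ is non-empty and represents the identity. Theorem \ref{thm:graphical}(b) gives a word $u$, labelling a path in some $\Theta_k$, that is completed to a cycle by at most three pieces. By (i), the pieces have total length less than $144k$, and the cycle has length greater than $mk\geq288k$. So $(u,k)$ is a reducing pair.

There are at most $|w|^3$ candidates for $(u,k)$. By Lemmas \ref{lem:decode} and \ref{lem:short}, each can be tested in polynomial time. After at most $|w|$ replacements we reach either the empty word or a non-empty word with no reducing pair. The original word represents the identity in the first case, and does not in the second. This proves (iii).

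Part (iv) follows from (ii), (iii) and Theorem \ref{thm:BORS}.
\end{proof}

\section{Quasi-local projections}
\label{sec:ql}

We keep the notation of Definition \ref{def:P}. The prime $p=p_k$ is odd, and Bertrand's postulate gives $p^2\geq|X_k|/4$. In particular $p_k\to\infty$. The operator $P_k$ is the orthogonal projection onto the span of the $p$ characters
\[
\chi_n(a,b)=e^{2\pi\mathrm i(an+bn^2)/p},\qquad n\in\F_p ,
\]
extended by zero from $\F_p^2$ to $X_k$. Its diagonal entries on $\F_p^2$ equal $p^{-1}$. Each off-diagonal entry is either zero or $p^{-2}$ times a quadratic Gauss sum, so
\begin{equation}
\label{eq:gauss}
|P_k(x,y)|\leq p^{-3/2}\qquad(x\neq y).
\end{equation}

The next lemma is the classical fourth moment estimate for a set with distinct pairwise sums; compare \cite{Rudin}.

\begin{lemma}
\label{lem:spread}
For every $E\subseteq X_k$, we have $\|1_EP_k\|\leq(8|E|/|X_k|)^{1/4}$.
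\end{lemma}

\begin{proof}
Let $f=\sum_n\alpha_n\chi_n$. Since $p$ is odd, the pair $(n+n',\,n^2+n'^2)$ determines $\{n,n'\}$. Expanding $|f|^4$ and averaging over $\F_p^2$ therefore gives
\[
p^{-2}\sum_x|f(x)|^4\leq2\Big(\sum_n|\alpha_n|^2\Big)^2=2p^{-4}\|f\|^4 .
\]
By the Cauchy--Schwarz inequality, $\|1_Ef\|^2\leq(2|E|/p^2)^{1/2}\|f\|^2$. Now use $p^2\geq|X_k|/4$.
\end{proof}

Part (v) of Theorem \ref{thm:main} is a case of the following proposition. The first half of the proof is the argument of \cite{LNSZ,Oz23}, with Lemma \ref{lem:spread} in place of an estimate for random subspaces. Quasi-local projections are also studied, from the side of $K$-theory, in \cite{LZZ}.

\begin{prop}
\label{prop:P}
Let $X$ be a discrete metric space of bounded geometry. Suppose that $\iota_k\colon X_k\to X$ are injective $L$-Lipschitz maps with disjoint images, where $L$ does not depend on $k$. Then $P=\bigoplus_kP_k$ is a quasi-local projection on $\ell^2(X)$, and its distance from $C^*_u(X)$ is $1/2$.
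\end{prop}

\begin{proof}
Let $E,F\subseteq X$ satisfy $d(E,F)>2Lr$, where $r$ is a positive integer. Let $E_k$ and $F_k$ be their preimages in $X_k$. Then $N_r(E_k)$ and $N_r(F_k)$ are disjoint, so one of them contains at most half of the vertices. By expansion,
\[
\min\{|E_k|,|F_k|\}\leq\kappa^{-r}|X_k|/2 .
\]
Lemma \ref{lem:spread} now gives
\[
\|1_EP1_F\|=\sup_k\|1_{E_k}P_k1_{F_k}\|\leq(4\kappa^{-r})^{1/4}.
\]
Thus $P$ is quasi-local.

Since $\|P-\frac12\|=\frac12$, the distance from $P$ to $C^*_u(X)$ is at most $1/2$. For the reverse inequality, let $a$ have finite propagation and put $\e=\|a-P\|$. We may assume that $\e<1$. By bounded geometry, there is $K$ such that each row of the matrix of $a$ has at most $K$ non-zero entries.

Fix $k$, and let $a_k$ be the compression of $a$ to the copy of $\ell^2(\F_p^2)$ on which $P_k$ is supported. Then $\|a_k-P_k\|\leq\e$. Write $\|\cdot\|_2$ for the Hilbert--Schmidt norm. As $P_k$ is a projection of rank $p$ on a space of dimension $p^2$,
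\begin{equation}
\label{eq:HS}
\|a_kP_k\|_2\geq(1-\e)\sqrt p,\qquad\|a_k\|_2\leq\sqrt p+\e p .
\end{equation}
On the other hand, if $\rho$ is a row of $a_k$, then \eqref{eq:gauss} gives
\begin{align*}
\rho P_k\rho^*&\leq p^{-1}\sum_x|\rho(x)|^2+p^{-3/2}\Big(\sum_x|\rho(x)|\Big)^2\\
&\leq p^{-1}(1+Kp^{-1/2})\sum_x|\rho(x)|^2 .
\end{align*}
Summing over the rows, we get $\|a_kP_k\|_2^2\leq p^{-1}(1+Kp^{-1/2})\|a_k\|_2^2$. Together with \eqref{eq:HS}, this yields
\[
(1-\e)^2\leq(1+Kp^{-1/2})(\e+p^{-1/2})^2 .
\]
Letting $k\to\infty$ gives $1-\e\leq\e$, that is, $\e\geq1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (v)]
The maps $\iota_k\colon X_k\to G$ are isometric and have disjoint images, and the inclusion of $G$ in $H$ is Lipschitz. So Proposition \ref{prop:P} applies to both groups.
\end{proof}

The example carries over to Roe's original setting. For a complete Riemannian manifold, the Roe algebra is the norm closure of the locally compact operators of finite propagation on its $L^2$-space.

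\begin{cor}
There is a closed Riemannian $4$-manifold $M$ whose universal cover $\widetilde M$ has the following two properties.
\begin{enumerate}
\item[(a)] Loops in $\widetilde M$ bound discs whose area is at most polynomial in their length.
\item[(b)] There is a locally compact, quasi-local projection on $L^2(\widetilde M)$ at distance at least $1/2$ from the Roe algebra of $\widetilde M$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $M$ with $\pi_1(M)=H$. Then (a) follows from Theorem \ref{thm:main}(iv), because the filling function of $\widetilde M$ is equivalent to the Dehn function of $H$ \cite{Bridson}.

Choose a unit vector $\phi\in L^2(\widetilde M)$ supported in a ball whose $H$-translates are disjoint. Define an isometry $V\colon\ell^2(H)\to L^2(\widetilde M)$ by $V\delta_h=h\phi$. For compactly supported $f$, the operator $fV$ has finite rank, so $VPV^*$ is locally compact. Orbit maps $H\to\widetilde M$ are quasi-isometries. Hence $VPV^*$ is quasi-local, and $V^*bV$ has finite propagation whenever $b$ does. For such $b$,
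\[
\|b-VPV^*\|\geq\|V^*bV-P\|\geq1/2 .\qedhere
\]
\end{proof}

By \cite[Theorem 2.8]{ST}, the projections constructed in this section commute with every Higson function modulo the compact operators. They therefore satisfy conditions (i)--(iii) of that theorem, and fail its condition (iv).

\section{More about the examples}
\label{sec:more}

The small cancellation constant $48/m$ can be made as small as we wish, at the price of a larger alphabet. We have made no attempt to economize on either the alphabet or the constants.

The degree of the polynomial that bounds the Dehn function of $H$ depends on the construction in \cite{BORS}, and is large. CAT(0) groups have quadratic Dehn functions and are exact \cite{Had}, so there is a gap between the positive results and our example.

\begin{question}
Is there a non-exact group with quadratic Dehn function? Is there one that is combable, or even automatic?
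\end{question}

The graphs $X_k$ form a tower of covering maps, and multiplication by $A$ or $B$ is carried out on the digits by a finite automaton. It is tempting to look for finitely many relations that deduce the relators of one level from those of the previous level, without simulating a general Turing machine.

\begin{question}
Does $G$, or a variant of it, embed in a finitely presented group with a short presentation?
\end{question}

\end{document}
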